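\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\tr}{^{\top}}
\begin{document}

\title{The vertex-minors of a graph over a finite field:\\ large rank-width forces them all, except over $GF(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Local complementation and vertex-minors are defined for symmetric matrices over any field. Over $GF(2)$, Geelen, Kwon, McCarty and Wollan [\emph{J. Combin. Theory Ser. B} \textbf{158} (2023), 93-116] proved that the vertex-minors forced by large rank-width are exactly the circle graphs. We prove that over every other finite field, large rank-width forces \emph{every} graph. Moreover, the graph can be placed on any prescribed vertices of a large well-linked set. Both statements fail over every infinite field.

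It follows that over each finite field other than $GF(2)$, every proper vertex-minor-closed class has bounded rank-width, graphs are well-quasi-ordered by vertex-minors, and a fixed vertex-minor can be tested for in polynomial time. It also follows that for graph states over these fields, unbounded entanglement width is sufficient for universal state preparation.

\bigskip

Mathematics Subject Classification. 05C50, 05C83, 81P68
\end{abstract}

\section{Introduction}

A looped simple graph is the same thing as a symmetric matrix over $GF(2)$, and its local complements are obtained by adding matrices of rank one. Nothing in this description requires the field to have two elements.

\begin{definition}
\label{graph}Let $\F$ be a field. An \emph{$\F$-graph} on a finite set $V$ is a symmetric $V\times V$ matrix $A$ over $\F$. Two $\F$-graphs are \emph{locally equivalent} if they are related by a sequence of the following operations, each performed at some vertex $v$.

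1. Change the \emph{loop} $A_{vv}$ to any element of $\F$.

2. Multiply the row and the column of $v$ by a nonzero scalar.

3. (\emph{Local complementation}) Replace $A$ by $A+t\,aa\tr$, where $t\in\F$ and $a$ is the column of $v$ with its diagonal entry replaced by $0$.

\noindent A \emph{vertex-minor} of $A$ is a principal submatrix of a locally equivalent graph.
\end{definition}

The binary theory is due to Bouchet \cite{Bu1, Bu2} and Oum \cite{O1}. It was extended to other fields by Bahramgiri and Beigi \cite{BB} and by Kant\'{e} and Rao \cite{KR}.

\begin{definition}
The \emph{cut-rank} $\rho(Z)$ of $Z\subseteq V$ is the rank of the submatrix $A[Z,V\setminus Z]$. The \emph{rank-width} of $A$ is the least $k$ for which there is a subcubic tree with leaf set $V$, each of whose edges displays a set of cut-rank at most $k$. A set $S\subseteq V$ is \emph{well-linked} if $\rho(Z)\geq\min\{|S\cap Z|,|S\setminus Z|\}$ for every $Z\subseteq V$.
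\end{definition}

A graph of rank-width greater than $k$ has a well-linked set of size $k$. Oum and Seymour \cite{OS} proved this for every integer-valued symmetric submodular function that is $0$ on $\varnothing$ and at most $1$ on singletons, so it holds over every field.

The \emph{adjacency matroid} of $A$ is the matroid represented by its columns. Brijder, Hoogeboom and Traldi \cite{BHT} described the behavior of binary adjacency matroids under local complementation, starting from two theorems of Jaeger: every binary matroid is an adjacency matroid \cite{J1}, but looped circle graphs yield only the cographic matroids \cite{J2}. Thus circle graphs form a proper vertex-minor-closed class, although their rank-width is unbounded. The grid theorem of Geelen, Kwon, McCarty and Wollan \cite{GKMW} says that every binary vertex-minor-closed class of unbounded rank-width contains them. For this reason the binary structure theory is built on circle graphs; see \cite{M}, and the announcement in \cite{BGMMW}.

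Which graphs play this role over other fields? As far as we know, the structural results for other fields have been confined to bounded rank-width \cite{KR, O2}. Our main theorem says that over the other finite fields there is no such class.

\begin{theorem}
\label{main}Let $\F$ be a finite field other than $GF(2)$, and let $h\geq1$. There is a number $k=k(\F,h)$ with this property: if $S$ is a well-linked set of at least $k$ vertices in an $\F$-graph $A$, then for every $T\subseteq S$ with $|T|\leq h$, every $\F$-graph on $T$ is a vertex-minor of $A$.
\end{theorem}

In the terminology of \cite{C}, every large well-linked set is \emph{$h$-vertex-minor universal}. In the binary case that property has been established for special constructions and for random graphs \cite{AFFMP, C}. Here it follows from connectivity alone. With the theorem of Oum and Seymour we obtain the following.

\begin{theorem}
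\label{grid}Let $\F$ be a finite field other than $GF(2)$. An $\F$-graph of rank-width greater than $k(\F,h)$ has vertex-minors isomorphic to all $\F$-graphs with $h$ vertices.
\end{theorem}

Jaeger's first theorem holds over every field, because $(I\;C)\tr(I\;C)$ has the same nullspace as $(I\;C)$. So Theorem \ref{grid} shows that his second theorem has no counterpart over these fields: once the rank-width of $A$ is large, every small $\F$-representable matroid is the adjacency matroid of a vertex-minor of $A$.

The hypothesis on the field cannot be weakened. (Classes of graphs are understood to be closed under isomorphism.)

\begin{theorem}
\label{fields}For a field $\F$, the following are equivalent.

1. Every proper vertex-minor-closed class of $\F$-graphs has bounded rank-width.

2. $\F$ is finite and $\F\neq GF(2)$.
\end{theorem}

Over $GF(2)$, the next two statements were proposed by Oum; see \cite{BGMMW, HMPC}. We prove them over all the other finite fields.

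\begin{corollary}
\label{wqo}Let $\F$ be a finite field other than $GF(2)$. In every infinite sequence of $\F$-graphs, some term is isomorphic to a vertex-minor of a later term.
\end{corollary}

\begin{corollary}
\label{test}Fix $h$ and a finite field $\F\neq GF(2)$. Given $\F$-graphs $A$ and $H$ with $V(H)\subseteq V(A)$ and $|V(H)|\leq h$, one can decide in polynomial time whether $H$ is a vertex-minor of $A$. Consequently every vertex-minor-closed class of $\F$-graphs can be recognized in polynomial time.
\end{corollary}

If $\F$ is finite and $\chi$ is a nontrivial additive character, the \emph{graph state} of $A$ is $\sum_{x\in\F^{V}}\chi(\sum_{u<v}A_{uv}x_{u}x_{v})\,|x\rangle$. Call a family of states \emph{universal} if every graph state over $\F$ can be prepared from some member by single-site operations and classical communication. Van den Nest, Miyake, D\"{u}r and Briegel \cite{VMDB} showed that a universal family must have unbounded entanglement width, which for graph states is rank-width. For qubits, Clifford operations and Pauli measurements do not give the converse, because they never lead out of the class of circle graph states; see \cite{HMPC}.

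\begin{corollary}
\label{states}1. Over a finite field other than $GF(2)$, a family of graph states is universal if and only if its rank-width is unbounded. Single-site Clifford operations and Pauli measurements suffice.

2. For every simple graph $H$ and every simple graph $G$ of sufficiently large rank-width, the qubit graph state of $H$ can be prepared from two copies of the qubit graph state of $G$, if each site may act jointly on its two qubits.
\end{corollary}

Our bound on $k(\F,h)$ comes from repeated use of Ramsey's theorem, so we make no claim that these preparations are efficient.

The plan of the proof is borrowed from \cite{GKMW}: pass to a weakly connected minor, find many large stars, and join them one at a time. Lemma \ref{weak} adapts an argument of \cite{GGRW, O1}, and Lemma \ref{distinct} adapts the disentangling argument of \cite{GKMW}. Where \cite{GKMW} sorts the resulting configurations into cases, we compute the Schur complements that an arbitrary connected configuration can produce. The key step, Lemma \ref{roots}, is related to McLaughlin's classification of groups generated by transvections \cite{ML1, ML2}, in which symmetric groups are exceptions peculiar to $GF(2)$. A similar contrast between $2$ and the odd primes was found by Dymara, Januszkiewicz and Przytycki for Fox colorings of tangles; see \cite{P}.

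Section 2 reviews isotropic systems. In Section 3 we construct the configurations, which we call arrays, and in Section 4 we compute their Schur complements. Theorem \ref{main} is proven in Section 5, Theorem \ref{fields} in Section 6, and the corollaries in Section 7.

\section{Isotropic systems}

In this section $\F$ is arbitrary. Lemmas \ref{pres} and \ref{link} are the usual facts from \cite{Bu2, O1}; we include proofs to show that they do not depend on the field.

\subsection{Presentations and minors}

For each $v\in V$ let $K_{v}$ be a two-dimensional space with a nondegenerate alternating form. For $Z\subseteq V$ let $K^{Z}$ be the orthogonal sum of the $K_{v}$ with $v\in Z$. An (isotropic) \emph{system} on $V$ is a subspace $L$ of $K^{V}$ with $L=L^{\perp}$.

Choose coordinates $(x_{v},z_{v})$ in each $K_{v}$ so that the form is $x_{v}z_{v}^{\prime}-z_{v}x_{v}^{\prime}$, and call the line $x_{v}=0$ the \emph{axis} at $v$. If no nonzero vector of $L$ has $x=0$, then $L=\{(x,Ax)\mid x\in\F^{V}\}$ for an $\F$-graph $A$. We call $A$ a \emph{presentation} of $L$.

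Let $a$ be a one-dimensional subspace (a \emph{line}) of $K_{v}$. To \emph{measure} $v$ along $a$ is to take the vectors of $L$ whose $v$-component lies in $a$, and drop that component. The result $L/a$ is a system on $V-v$. Measurements at different vertices commute, and the systems they produce are the \emph{minors} of $L$. Measuring $v$ along its axis deletes $v$ from the presentation.

\begin{lemma}
\label{pres}1. Every presentation of a minor of $L$ is a principal submatrix of a presentation of $L$. In particular, $L$ has a presentation.

2. The presentations of $L$ form one local equivalence class.
\end{lemma}

\begin{proof}
1. Given a presentation of $L/a$, use $a$ as the axis at $v$. This fails only if $a\subseteq L$. In that case all measurements of $v$ give the same minor, and any other line serves as the axis.

2. The coordinate changes that preserve the axes are operations 1 and 2 of Definition \ref{graph}. If $A_{vv}=0$, replacing $x_{v}$ by $x_{v}-tz_{v}$ is operation 3, and it can move the axis to any line except $z_{v}=0$.

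Now let $D$ be the set of vertices at which a second presentation has different axes. Change loops so that these axes are the lines $z_{v}=0$; then $A[D]$ is nonsingular. Let $v\in D$. If $A_{vv}=0$, a local complementation at a neighbor of $v$ in $D$ makes $A_{vv}\neq0$ without enlarging $D$. Once $A_{vv}\neq0$, operations at $v$ can move its axis to the required line. The result follows by induction on $|D|$.
\end{proof}

So the vertex-minors of a presentation of $L$ are exactly the presentations of minors of $L$.

If $A[X]$ is nonsingular, we may replace $(x_{v},z_{v})$ by $(z_{v},-x_{v})$ for all $v\in X$. This is called \emph{pivoting} on $X$. The new presentation restricts to $-A[X]^{-1}$ on $X$, and to the Schur complement $A[Y]-A[Y,X]A[X]^{-1}A[X,Y]$ on $Y=V\setminus X$.

\subsection{Connectivity}

We have $\rho(Z)=|Z|-\dim(L\cap K^{Z})$, so $\rho$ depends only on $L$. It is symmetric and submodular. If $v\notin Z$ is measured, the cut-rank of $Z$ in the minor is at most each of $\rho(Z)$ and $\rho(Z+v)$, and differs from each by at most $1$. For disjoint sets $X_{1},X_{2}$ let $\kappa(X_{1},X_{2})$ be the minimum of $\rho(Z)$ over $X_{1}\subseteq Z\subseteq V\setminus X_{2}$.

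\begin{lemma}
\label{link}If $a\neq b$ are lines of $K_{v}$ and $P,Q\subseteq V-v$, then
\[
\rho_{L/a}(P)+\rho_{L/b}(Q)\geq\rho(P\cap Q)+\rho((P\cup Q)+v)-1.
\]
Consequently, if $v\notin X_{1}\cup X_{2}$ then at most one measurement of $v$ decreases $\kappa(X_{1},X_{2})$.
\end{lemma}

\begin{proof}
Let $L_{1}=L\cap(K^{P}+a)$ and $L_{2}=L\cap(K^{Q}+b)$. The left side is at least $|P|+|Q|-\dim L_{1}-\dim L_{2}$. As $L_{1}\cap L_{2}=L\cap K^{P\cap Q}$ and $L_{1}+L_{2}\subseteq L\cap K^{(P\cup Q)+v}$, the inequality follows. If both measurements decreased $\kappa$, it would give $2\kappa-2\geq2\kappa-1$.
\end{proof}

We will use one more observation. Suppose some vertices of $Y$ are measured, and the cut-rank of $V\setminus Y$ does not change. Then the vectors supported on $V\setminus Y$ do not change, by a dimension count. Hence no subset of $V\setminus Y$ changes its cut-rank.

Call a system \emph{weakly connected} if $\min\{|Z|,|V\setminus Z|\}\leq16^{\rho(Z)}$ for every $Z$.

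\begin{lemma}
\label{weak}Suppose $S$ is well-linked in $L$, but in no proper minor of $L$ whose vertex set contains $S$. If $\rho(Z)\leq j$ and $|Z\cap S|\leq j$, then $|Z|\leq16^{j}$. In particular, $L$ is weakly connected.
\end{lemma}

\begin{proof}
Let $g(0)=0$ and $g(j)=4g(j-1)+1$. We show that if $Y\cap S=\varnothing$ and $\rho(Y)\leq j$, then $|Y|\leq g(j)$. This suffices, as $\rho(Z\setminus S)\leq2j$ and $j+g(2j)\leq16^{j}$.

If $j=0$ then $Y$ could be deleted, so it is empty. Suppose $j>0$ and $|Y|>g(j)$. Choose $v\in Y$ and let $Y^{\prime}=Y-v$. By induction $\rho(Y)=j$ and $\rho(Y^{\prime})\geq j$. By Lemma \ref{link} there are two lines $a,b$ at $v$ with $\rho_{L/a}(Y^{\prime})=\rho_{L/b}(Y^{\prime})=j$.

Some set $X$ shows that $S$ is not well-linked in $L/a$. If $\rho_{L/a}(X\cap Y^{\prime})\geq j$, then by submodularity $X\cup Y^{\prime}$ shows this too. Its complement lies in $V\setminus Y$, and so has the same cut-rank in $L$; this is impossible. The same applies to the complement of $X$. Hence $Y^{\prime}$ is the union of two sets $P_{1},P_{2}$ of cut-rank less than $j$ in $L/a$. Likewise it is the union of two such sets $Q_{1},Q_{2}$ for $L/b$.

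By Lemma \ref{link}, one of $P_{s}\cap Q_{t}$ and $(P_{s}\cup Q_{t})+v$ has cut-rank less than $j$ in $L$. Either way $|P_{s}\cap Q_{t}|\leq g(j-1)$. Thus $|Y|\leq4g(j-1)+1$, a contradiction.
\end{proof}

\begin{lemma}
\label{distinct}Let $A$ be an $\F$-graph, let $X_{1},X_{2}$ be disjoint sets of vertices, and let $X=X_{1}\cup X_{2}$. Then $A$ has a vertex-minor $A^{\prime}$ with $A^{\prime}[X]=A[X]$ and the same value of $\kappa(X_{1},X_{2})$, in which the rows $A^{\prime}[y,X]$ with $y\notin X$ are distinct.
\end{lemma}

\begin{proof}
Suppose $y\neq y^{\prime}$ lie outside $X$ and $A[y,X]=A[y^{\prime},X]$. Let $c=A_{yy^{\prime}}$, and give $y$ and $y^{\prime}$ the loops $c+1$ and $c-1$. Then $A[\{y,y^{\prime}\}]$ has determinant $-1$, and the entries of its inverse sum to $0$. So pivoting on $\{y,y^{\prime}\}$ preserves $A[X]$, and it changes the axis at $y$. By Lemma \ref{link}, $y$ can be deleted either before or after the pivot without decreasing $\kappa(X_{1},X_{2})$. Repeat this as long as possible.
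\end{proof}

\section{Arrays}

In Sections 3--5, $\F$ is a fixed finite field with $q\geq3$ elements. All bounds may depend on $q$.

Two sequences $(x_{l})$ and $(y_{l})$ of distinct vertices are \emph{coupled} if for all $l\neq l^{\prime}$, the four entries of $A[\{x_{l},x_{l^{\prime}}\},\{y_{l},y_{l^{\prime}}\}]$ are not all equal. This property survives if the index set is restricted or reordered. The next lemma is a simple form of a Ramsey theorem for matrices \cite{DOOV}.

\begin{lemma}
\label{couple}If $X\cap Y=\varnothing$ and $A[X,Y]$ has at least $q^{m}$ distinct rows, then there are coupled sequences $x_{1},\ldots,x_{m}\in X$ and $y_{1},\ldots,y_{m}\in Y$.
\end{lemma}

\begin{proof}
Discard repeated rows. Choose a nonconstant column $y_{1}$, and keep the rows in which it takes a most frequent value. Let $x_{1}$ be a row that is not kept. Continue with the kept rows, of which there are at least $q^{m-1}$. For $l<l^{\prime}$, column $y_{l}$ has different entries in rows $x_{l}$ and $x_{l^{\prime}}$.
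\end{proof}

\begin{definition}
Let $T\subseteq V$ and let $I$ be a finite set. An \emph{array over $T$} of \emph{width} $|I|$ and \emph{length} $n\geq2$ consists of distinct vertices $a_{i}^{l}\notin T$, for $i\in I$ and $1\leq l\leq n$, such that for some matrices $P,Q,B$,
\[
A(a_{i}^{l},a_{j}^{l^{\prime}})=P_{ij}\ \ (l<l^{\prime}),\qquad A(a_{i}^{l},a_{j}^{l})=Q_{ij}\ \ (i\neq j),\qquad A(t,a_{i}^{l})=B_{ti}\ \ (t\in T).
\]
The vertices with a given $l$ form a \emph{layer}, and those with a given $i$ form a \emph{strand}. The \emph{coupling graph} on $I$ joins $i$ and $j$ if their strands are coupled, that is, if $P_{ij},Q_{ij},P_{ji}$ are not all equal. The array is \emph{connected} if this graph is connected.
\end{definition}

By Ramsey's theorem, among sufficiently many disjoint $I$-tuples of distinct vertices outside $T$, there are $n$ that form the layers of an array over $T$. The number needed depends only on $n$, $|I|$ and $|T|$.

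\begin{proposition}
\label{connect}For all $w,r,n$ there is an $n^{\prime}$ with the following property. Suppose a presentation of a weakly connected system has an array of width $w$ and length $n^{\prime}$ over a set $T$ of size $r$. Then some presentation has a connected array of length $n$ over $T$, whose width is between $w$ and $3w$, and whose matrix $B$ contains the original one as a submatrix.
\end{proposition}

\begin{proof}
By induction, it suffices to decrease the number of components of the coupling graph while adding at most two strands and keeping any prescribed length.

Let $X_{1}$ consist of $T$ and the strands of one component, and let $X_{2}$ consist of the other strands. The vertices of a strand in $X_{2}$ have identical columns in $A[X_{1},X_{2}]$, so this matrix has rank at most $w$. Weak connectivity gives $\kappa(X_{1},X_{2})\geq\log_{16}n^{\prime}$. Let $A^{\prime}$ be given by Lemma \ref{distinct}, with vertex set $X_{1}\cup X_{2}\cup Y$. By Lemma \ref{pres}, it is enough to find the new array in $A^{\prime}$.

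For $y\in Y$ let $\alpha(y)=A^{\prime}[y,X_{1}]$ and $\beta(y)=A^{\prime}[y,X_{2}]$. Fix $m$. We claim that if $n^{\prime}$ is large, there are sequences $x_{1},\ldots,x_{m}$ and $y_{1},\ldots,y_{m}$ in $Y$, either equal or coupled, such that the $\alpha(x_{l})$ are distinct and the $\beta(y_{l})$ are distinct.

The pairs $(\alpha(y),\beta(y))$ are distinct, so they are the edges of a simple bipartite graph. A matching of size $m$ in this graph gives equal sequences. Otherwise the graph has a vertex cover of size less than $m$. Let $Y_{1}$ consist of those $y$ for which $\beta(y)$ is in the cover, and let $Y_{2}=Y\setminus Y_{1}$. The ranks of $A^{\prime}[Y_{1},X_{2}]$ and $A^{\prime}[X_{1},Y_{2}]$ sum to less than $m$, so
\[
\operatorname{rank}A^{\prime}[Y_{1},Y_{2}]\geq\rho(X_{1}\cup Y_{1})-w-m\geq\log_{16}n^{\prime}-w-m.
\]
Lemma \ref{couple} gives long coupled sequences in $Y_{1}$ and $Y_{2}$. The map $\alpha$ is at most $m$-to-one on $Y_{1}$, and $\beta$ is at most $m$-to-one on $Y_{2}$. Passing to subsequences proves the claim.

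Now let $m$ be large. The $\alpha(x_{l})$ have at least $m/q^{r}$ distinct restrictions to $X_{1}\setminus T$. By Lemma \ref{couple} and the pigeonhole principle, a long subsequence of $(x_{l})$ is coupled with a sequence $(c_{l})$ lying in one strand in $X_{1}$. After restricting the index set again, $(y_{l})$ is coupled with a sequence $(d_{l})$ lying in one strand in $X_{2}$.

For each remaining $l$, form a tuple from $x_{l}$, $y_{l}$ (listed once if they are equal), the part of the layer of $c_{l}$ in $X_{1}$, and the part of the layer of $d_{l}$ in $X_{2}$. Extract an array over $T$ from these tuples. Strands that were coupled remain coupled, and the new strands join two of the old components.
\end{proof}

\section{The Schur complements of an array}

Fix the matrices $P,Q,B$ of a connected array. For now, suppose that it has as many layers as we wish. Let $\Omega=P-P\tr$, which we regard as an alternating form on $\F^{I}$.

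Select a set $X$ of vertices of the array, and choose their loops. Let $s$ be the $I\times X$ matrix in which the column of $a_{i}^{l}$ is the unit vector $e_{i}$. Then $A[T,X]=Bs$. Put
\[
M=A[X]-s\tr Ps.
\]
When $X$ is ordered by layers, $M$ is block lower triangular. The entry in the row of $a_{i}^{l}$ and the column of $a_{j}^{l^{\prime}}$ is $0$ if $l<l^{\prime}$, and $-\Omega_{ij}$ if $l>l^{\prime}$. If $l=l^{\prime}$ and $i\neq j$, it is $Q_{ij}-P_{ij}$. The diagonal of $M$ can be chosen freely.

Let $\N$ be the set of all matrices $N=sM^{-1}s\tr$ that arise from selections with $M$ nonsingular. The empty selection gives $N=0$. We have $\det A[X]=\det M\det(1+PN)$ and $A[X]M^{-1}s\tr=s\tr(1+PN)$. So whenever $1+PN$ is nonsingular we may pivot on $X$, and we obtain the following vertex-minor on $T$:
\begin{equation}
A[T]-B\Gamma B\tr,\qquad\text{where }\Gamma=sA[X]^{-1}s\tr=N(1+PN)^{-1}. \label{schur}
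\end{equation}

Suppose one selection is followed by another in later layers. Inverting a block triangular matrix shows that
\begin{equation}
N_{1},N_{2}\in\N\quad\Longrightarrow\quad N_{1}\circ N_{2}:=N_{1}+N_{2}+N_{2}\Omega N_{1}\in\N. \label{prod}
\end{equation}
In a selection that produces a given $N$ with as few layers as possible, the initial segments produce distinct matrices. Hence an array of length $q^{|I|^{2}}$ produces all of $\N$.

Let $\R$ be the set of $u\in\F^{I}$ such that $t\,uu\tr\in\N$ for every $t\in\F$. It is closed under scalar multiplication, and selecting a single vertex shows that it contains each $e_{i}$. For subspaces $U,W\subseteq\F^{I}$, let $U\otimes W$ be the span of the matrices $uw\tr$ with $u\in U$ and $w\in W$.

\begin{lemma}
\label{rules}1. If $u,v\in\R$ and $v\tr\Omega u\neq0$, then $\R$ contains the span of $u$ and $v$.

2. If $\Omega$ vanishes on $U$, then $\N\cap(U\otimes U)$ is closed under addition. If also $U\subseteq\R$, then $\N$ contains every symmetric matrix in $U\otimes U$.
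\end{lemma}

\begin{proof}
Let $\omega=v\tr\Omega u$. For all $c,t\in\F$, expanding (\ref{prod}) gives
\[
\big((-c\,vv\tr)\circ(t\,uu\tr)\big)\circ(c\,vv\tr)=t\,(u+c\omega v)(u+c\omega v)\tr.
\]
This proves part 1. In part 2 the operation $\circ$ is addition, and the symmetric matrices in $U\otimes U$ are spanned by the matrices $uu\tr$.
\end{proof}

\begin{lemma}
\label{roots}$\R=\F^{I}$.
\end{lemma}

\begin{proof}
We show by induction that $\F^{J}\subseteq\R$ whenever $J$ is connected in the coupling graph. Let $|J|\geq2$, and choose $i\neq j$ so that $J-i$ and $J-j$ are connected. By induction, $\R$ contains the hyperplanes $U_{1}=\F^{J-i}$ and $U_{2}=\F^{J-j}$ of $\F^{J}$.

\textbf{Case 1}. Suppose $\Omega$ vanishes on $\F^{J}$. In one layer, select the vertices of a shortest path from $i$ to $j$ in $J$. Then $M$ is symmetric and tridiagonal, and its entries next to the diagonal are nonzero. Choosing the diagonal entries in order, we can make the leading principal minors nonzero and give $\det M$ any nonzero value. The $(i,j)$ entry of $M^{-1}$ is a fixed nonzero scalar divided by $\det M$.

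So $\N$ contains symmetric matrices in $\F^{J}\otimes\F^{J}$ with all possible $(i,j)$ entries. By Lemma \ref{rules}, the other entries can be adjusted freely using $U_{1}\otimes U_{1}$ and $U_{2}\otimes U_{2}$. Hence $\F^{J}\subseteq\R$.

\textbf{Case 2}. Suppose $\Omega$ does not vanish on $\F^{J}$, and let $w\in\F^{J}$ lie outside $U_{1}\cup U_{2}$.

First suppose $w$ is not in the radical of $\Omega$ on $\F^{J}$. The vectors lying in exactly one of $U_{1},U_{2}$ span $\F^{J}$, so one of them, $u$, has $u\tr\Omega w\neq0$. The plane spanned by $u$ and $w$ contains a nonzero vector $v$ of the other hyperplane. Then $u$ and $v$ span the plane, so $v\tr\Omega u\neq0$. Part 1 of Lemma \ref{rules} gives $w\in\R$.

Now suppose $w$ is in the radical. Choose $u\in\F^{J}$ outside the radical, and choose $c\in\F\setminus\{0,1\}$. The vectors $u$, $u+w$ and $u+cw$ are outside the radical, so they are in $\R$. The form $\Omega$ vanishes on their span, and
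\[
(u+cw)(u+cw)\tr-c\,(u+w)(u+w)\tr+(c-1)\,uu\tr=(c^{2}-c)\,ww\tr.
\]
Part 2 of Lemma \ref{rules} gives $w\in\R$.
\end{proof}

The choice of $c$ is the essential use of the hypothesis $\F\neq GF(2)$.

\begin{definition}
An \emph{$(r,n)$-fan} with \emph{center} $T$ consists of a set $T$ of $r$ vertices and disjoint $n$-element sets $C_{1},\ldots,C_{r}$ outside $T$, such that for some nonsingular matrix $B$ we have $A(t,v)=B_{ti}$ whenever $t\in T$ and $v\in C_{i}$.
\end{definition}

\begin{proposition}
\label{use}Let $h,m\geq0$ and $r=3h+3m+3$, and let $n$ be sufficiently large in terms of $r$. Suppose a presentation of a weakly connected system $L$ has an $(r,n)$-fan with center $T$, and let $T_{0}\subseteq T$ have size $h$. Then there are a presentation $A$ of $L$ and an $m$-element set $T_{1}\subseteq T\setminus T_{0}$ such that, in the coordinates of $A$, every $\F$-graph on $T_{0}\cup T_{1}$ that restricts to $A[T_{0}]$ presents a minor of $L$.
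\end{proposition}

\begin{proof}
By Ramsey's theorem and Proposition \ref{connect}, some presentation $A$ has a connected array over $T$ of width at most $3r$ and length $q^{9r^{2}}$, with $\operatorname{rank}B=r$. For $t\in T$ choose $w_{t}\in\F^{I}$ with $Bw_{t}=e_{t}$. Let $W$ be spanned by the $w_{t}$ with $t\in T_{0}$, and let $W^{\prime}$ be spanned by the others.

There is an $m$-dimensional subspace $U\subseteq W^{\prime}$ such that
\begin{equation}
u\tr Pv=v\tr Pu=0\qquad\text{for all }u\in U,\ v\in U+W. \label{iso}
\end{equation}
Indeed, suppose $U$ has been built up to dimension $j<m$. The vectors of $W^{\prime}$ that are $P$-orthogonal on both sides to $U+W$ form a space in which $U$ has a complement of dimension at least $r-3h-3j\geq3$. By Chevalley's theorem, this complement contains a nonzero $u$ with $u\tr Pu=0$. Add it to $U$.

The space $BU$ has dimension $m$, and its vectors vanish on $T_{0}$. So there are an $m$-element set $T_{1}\subseteq T\setminus T_{0}$ and a basis $(u_{y})_{y\in T_{1}}$ of $U$ such that $Bu_{y}$ restricts to $e_{y}$ on $T_{0}\cup T_{1}$.

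Choose arbitrary vectors $c_{y}\in W$, and let $N_{y}=u_{y}c_{y}\tr+c_{y}u_{y}\tr$. By (\ref{iso}) and Lemmas \ref{rules} and \ref{roots}, each $N_{y}$ is in $\N$, and so is each symmetric $E\in U\otimes U$. Combine the $N_{y}$ using $\circ$, and then append $E$. By (\ref{iso}) the result is
\[
N=\sum_{y}N_{y}+E_{0}+E,
\]
where $E_{0}\in U\otimes U$ does not depend on $E$. Also by (\ref{iso}), $NPN$ lies in $U\otimes U$ and does not depend on $E$, and $NPNPN=0$. Hence $1+PN$ is nonsingular, and $\Gamma=N-NPN$.

The matrix $\Gamma$ is symmetric by (\ref{schur}). So by choosing $E$, we can make $\Gamma-\sum_{y}N_{y}$ any symmetric element of $U\otimes U$. The $T_{0}\times T_{0}$ block of $B\Gamma B\tr$ is zero. Its $T_{1}\times T_{0}$ block can be prescribed through the $c_{y}$, and then its $T_{1}\times T_{1}$ block can be prescribed through $E$. Now apply (\ref{schur}).
\end{proof}

\section{Theorem \ref{main}}

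It remains to find fans. We first find one with an unspecified center, and then use the resulting minors to find one with a prescribed center.

\subsection{Fans with unspecified centers}

\begin{lemma}
\label{fan}For all $r$ and $n$, every weakly connected system with sufficiently many vertices has a presentation with an $(r,n)$-fan.
\end{lemma}

\begin{proof}
It suffices to find vertices and $n$-element sets as in the definition of a fan, with a matrix of rank at least $r$. By Ramsey's theorem and Proposition \ref{connect} with $T=\varnothing$, some presentation has a connected array of length $n+q^{r}$, whose width is as large as we wish. If $\operatorname{rank}P\geq r$, use the vertices of the first layer and the remaining parts of the strands. So suppose $\operatorname{rank}P<r$. A large connected graph has a vertex of large degree or a long induced path, so there are two cases.

\textbf{Case 1}. Suppose some $i$ has at least $nq^{3}$ neighbors in the coupling graph. Let $J$ be a set of $n$ neighbors $j$ with the same triple $(P_{ij},Q_{ij},P_{ji})$. Use the vertices $a_{i}^{l}$ and the sets $\{a_{j}^{l}\mid j\in J\}$. Their matrix is constant above, on and below the diagonal, and the three constants are not all equal. Its rows are therefore distinct. There are more than $q^{r}$ of them, so its rank is at least $r$.

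\textbf{Case 2}. Suppose the coupling graph has a long induced path. On the vertices of this path, $\Omega_{ij}=0$ unless $i$ and $j$ are consecutive. As $\operatorname{rank}\Omega<2r$, fewer than $3r$ edges of the path have $\Omega_{ij}\neq0$. So we can choose $2r$ long, disjoint, pairwise nonadjacent subpaths, on whose union $J$ the matrix $P$ is symmetric.

Let $X$ be the corresponding part of the first layer. Then $A[X]=M+P[J]$, where $M$ is a direct sum of $2r$ symmetric tridiagonal matrices with nonzero entries next to the diagonal. Choose the loops in order, keeping the leading principal minors of both $M$ and $A[X]$ nonzero. Each step excludes at most two of the $q$ values. Pivot on $X$. The new presentation restricts on $X$ to $-M^{-1}+E$, with $\operatorname{rank}E<r$.

Let $t_{1},\ldots,t_{2r}$ be the first vertices of the subpaths. The row of $t_{i}$ in $M^{-1}$ vanishes outside the $i$th subpath. On that subpath it has no two consecutive zeros, for otherwise the three-term recurrence given by $M$ would make the whole row zero. By the pigeonhole principle, there is an $n$-element set $C_{i}\not\ni t_{i}$ in the subpath on which this row is a nonzero constant, and on which the rows of $t_{1},\ldots,t_{2r}$ in $E$ are constant. The matrix of the $t_{i}$ and the $C_{i}$ is a nonsingular diagonal matrix plus a matrix of rank less than $r$. Its rank exceeds $r$.
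\end{proof}

Lemma \ref{fan} and the case $h=0$ of Proposition \ref{use} give the following.

\begin{proposition}
\label{unrooted}For every $\F$-graph $H$, every weakly connected system with sufficiently many vertices has a minor with a presentation isomorphic to $H$.
\end{proposition}

\subsection{Fans with prescribed centers}

\begin{lemma}
\label{rooted}Let $L$ and $S$ be as in Lemma \ref{weak}, with $|S|$ sufficiently large in terms of $r$ and $n$. Then every $r$-element set $T\subseteq S$ is the center of an $(r,n)$-fan in some presentation of $L$.
\end{lemma}

\begin{proof}
Let $d=nq^{r}$ and $c=(2r+1)d$. There is a system $L_{*}$ on a set $U$ with $|U|>2c+2\cdot16^{r}$, such that
\begin{equation}
\rho_{L_{*}}(Z)\geq\min\{|Z|,|U\setminus Z|,c\}\qquad\text{for all }Z\subseteq U. \label{conn}
\end{equation}
A large random graph presents such a system, by a union bound: a random $a\times b$ matrix has rank at most $j\leq\min\{a,b\}$ with probability at most $4q^{-(a-j)(b-j)}$. By (\ref{conn}), every nonzero vector of $L_{*}$ has more than $c$ nonzero components. Applying Proposition \ref{unrooted} to $r+1$ disjoint copies, we may assume that $L_{*}$ is a minor of $L$ and $U\cap T=\varnothing$.

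Call $Z$ \emph{small} if $T\subseteq Z$ and $|Z\cap U|\leq|U|/2$. Every small set has cut-rank at least $r$ in $L$. For otherwise $|S\setminus Z|<r$, as $S$ is well-linked, and then Lemma \ref{weak} gives $|V\setminus Z|\leq16^{r}<|U|/2$.

Let $L^{\prime}$ be a minimal minor of $L$, on a set $V^{\prime}\supseteq T\cup U$, that has $L_{*}$ as a minor and in which every small set has cut-rank at least $r$. Call a small set \emph{tight} if its cut-rank in $L^{\prime}$ is $r$. For instance, $T$ is tight. By (\ref{conn}), a tight set has at most $r$ vertices in $U$. So the union of two tight sets is small, and by submodularity it is tight.

Each $v\in V^{\prime}\setminus(T\cup U)$ can be measured so as to keep $L_{*}$ as a minor. By minimality this produces a small set of cut-rank less than $r$, and that set together with $v$ is tight in $L^{\prime}$. Hence there is a tight set $Z\supseteq V^{\prime}\setminus U$.

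Start with $Y=Z$. As long as some vector of $L^{\prime}$ has between $1$ and $d$ nonzero components outside $Y$, add its support to $Y$. We claim that this happens at most $2r$ times. The restrictions of the chosen vectors to $V^{\prime}\setminus Z$ are linearly independent. In the space of all restrictions of vectors of $L^{\prime}$ to $V^{\prime}\setminus Z$, the subspace $L^{\prime}\cap K^{V^{\prime}\setminus Z}$ has codimension $2\rho(Z)=2r$. So $2r+1$ steps would give a nonzero vector of $L^{\prime}$ supported on at most $c$ vertices of $U$. It would belong to $L_{*}$, which is impossible.

The final set $Y$ has at most $r+2rd\leq c$ vertices in $U$, so it is small. Hence $\kappa(T,V^{\prime}\setminus Y)=r$. By Lemma \ref{link} we can measure $Y\setminus T$ to obtain a minor $L^{\prime\prime}$ in which $\rho(T)=r$. No nonzero vector of $L^{\prime\prime}$ is supported on $T$. By the choice of $Y$, every nonzero vector of $L^{\prime\prime}$ therefore has more than $d$ nonzero components outside $T$.

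Let $A$ present $L^{\prime\prime}$, and consider the vectors of $\F^{T}$ that occur as $A[T,v]$ for at least $n$ vertices $v\notin T$. If some nonzero $x\in\F^{T}$ were orthogonal to all of them, then $(x,Ax)$ would have fewer than $nq^{r}=d$ nonzero components outside $T$. So they span $\F^{T}$, and a basis chosen from them gives the fan. By Lemma \ref{pres}, it appears in a presentation of $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $L$ be the system presented by the given graph, and let $T_{0}\subseteq S$. We may assume $|T_{0}|=h$. We show that every system $\Lambda$ on $T_{0}$ is a minor of $L$.

Passing to a minor, we may assume that $L$ is as in Lemma \ref{weak}. Let $m=h^{2}+h$, and extend $T_{0}$ to a set $T\subseteq S$ of size $3h+3m+3$. If $|S|$ is large enough, Lemma \ref{rooted} allows us to apply Proposition \ref{use}. Let $A$ and $T_{1}$ be as given there.

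Let $X\subseteq\F^{T_{0}}$ be the projection of $\Lambda$ to the $x$-coordinates. For $(x,z),(x^{\prime},z^{\prime})\in\Lambda$, the value $x\tr z^{\prime}=z\tr x^{\prime}$ defines a symmetric bilinear form on $X$. Extending it to a symmetric matrix $C$, we have
\[
\Lambda=\{(x,Cx+z)\mid x\in X,\ z\in X^{\perp}\}.
\]
Write $C-A[T_{0}]$ as a sum of $h^{2}$ matrices $t\,cc\tr$, and choose $h$ further vectors $c$ that span $X^{\perp}$. Extend $A[T_{0}]$ to a graph on $T_{0}\cup T_{1}$ that is zero on $T_{1}\times T_{1}$, and whose $T_{0}\times T_{1}$ block has these $m$ vectors $c$ as its columns. This graph presents a minor of $L$.

Let $y\in T_{1}$ have column $c$. Measuring $y$ along the line $x_{y}=tz_{y}$ adds $t\,cc\tr$ to the graph on $T_{0}$. Measuring it along $z_{y}=0$ imposes the condition $c\tr x=0$, and allows any multiple of $c$ to be added to $z$. Use the first kind of measurement for the first $h^{2}$ vertices, and the second kind for the others. The result is $\Lambda$.
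\end{proof}

\section{Two examples and Theorem \ref{fields}}

Theorem \ref{grid} gives the implication $2\Rightarrow1$ of Theorem \ref{fields}. The converse follows from two examples.

Over $GF(2)$, the looped circle graphs are closed under vertex-minors and have unbounded rank-width \cite{GKMW}. They form a proper class, as noted in the introduction.

Now let $\F$ be infinite. Choose $y_{1},\ldots,y_{n}\in\F$ with distinct squares, and let $A_{uv}=1/(y_{u}+y_{v})$ for $u\neq v$. Each matrix $A[Z,V\setminus Z]$ is a Cauchy matrix, so it has full rank. Thus $V$ is well-linked, and the rank-width of $A$ is at least $n/3$.

On any system whose vertex set is contained in $V$, consider the alternating form
\[
\phi(\ell,\ell^{\prime})=\sum_{v}y_{v}^{2}\,\langle\ell_{v},\ell_{v}^{\prime}\rangle.
\]
Its rank does not increase when a vertex $v$ is measured, because the term of $v$ vanishes on vectors whose $v$-components lie in a common line. In a presentation $A^{\prime}$, the matrix of $\phi$ has entries $(y_{u}^{2}-y_{v}^{2})A_{uv}^{\prime}$. (The rank of such a matrix is known as a displacement rank \cite{KS}.) For $A$ these entries are $y_{u}-y_{v}$, so the rank is at most $2$. For a graph consisting of two disjoint edges, the rank is $4$.

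Hence the graphs with no vertex-minor consisting of two disjoint edges have unbounded rank-width. This completes the proof of Theorem \ref{fields}. Over a finite field the same construction works with $n\geq|\F|/2$, so the number $k(\F,4)$ must grow with $|\F|$.

\section{Corollaries \ref{wqo}, \ref{test} and \ref{states}}

Again $\F$ is a finite field with $q\geq3$ elements.

\subsection{Corollary \ref{wqo}}

Oum \cite{O2} proved that in every infinite sequence of symmetric matrices of bounded rank-width over a fixed finite field, some term is isomorphic to a principal submatrix of a Schur complement in a later term. Such a submatrix is a vertex-minor. If instead the rank-width is unbounded, Theorem \ref{grid} shows that the first term is isomorphic to a vertex-minor of a later one.

\subsection{Corollary \ref{test} and irrelevant vertices}

\begin{proposition}
\label{irrel}Let $k_{0}>h$ be large enough for Theorem \ref{main} with $h+1$ in place of $h$. Suppose $S$ is a well-linked set of size $8k_{0}$ in $L$, and $T\subseteq V$ has size at most $h$. Then there is a $v\in S\setminus T$ such that for every line $a$ at $v$, the systems $L$ and $L/a$ have the same minors on $T$.
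\end{proposition}

\begin{proof}
Call $Z$ \emph{light} if $|Z\cap S|\leq4k_{0}$; then $|Z\cap S|\leq\rho(Z)$. Call $X$ \emph{free} if $\rho(Z)\geq|Z\cap X|$ for all light $Z$.

Suppose $X$ is free and $|X|\leq k_{0}$. The light sets with $\rho(Z)=|Z\cap X|$ have at most $k_{0}$ vertices in $S$, so by submodularity they are closed under union. Let $\operatorname{cl}(X)$ be the largest of them. It contains $X$, and $X+u$ is free for each $u\notin\operatorname{cl}(X)$.

Let $T_{0}$ be a maximal free subset of $T$, and let $Z=\operatorname{cl}(T_{0})$. Then $T\subseteq Z$ and $\rho(Z)=|T_{0}|$. Choose any $v\in S\setminus Z$, and extend $T_{0}+v$ to a free set $S^{\prime}$ of size $k_{0}$. Freeness gives $S^{\prime}\cap Z=T_{0}$. By Lemma \ref{link}, we can measure $Z\setminus T_{0}$ to obtain a minor $L_{1}$, with cut-rank function $\rho_{1}$, in which $\rho_{1}(T_{0})=|T_{0}|$. The systems $L$ and $L_{1}$ have the same space $E_{0}$ of vectors supported on $V\setminus Z$.

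The set $S^{\prime}$ is well-linked in $L_{1}$. To see this, suppose $\rho_{1}(Y)<k_{0}$. Replacing $Y$ by its complement if necessary, we may assume that $Y$ contains at most half of $S\setminus Z$. Then $\rho(Y\cup Z)=\rho_{1}(Y\cup T_{0})<2k_{0}$, and $Y\cup Z$ has at most $5k_{0}$ vertices in $S$. As $S$ is well-linked, $Y\cup Z$ is light. Therefore
\[
\rho_{1}(Y)\geq\rho(Y\cup Z)-|T_{0}\setminus Y|\geq|Y\cap S^{\prime}|.
\]

Both $L$ and $L_{1}$ restrict on $V\setminus Z$ to $E=E_{0}^{\perp}$. For a choice $\sigma$ of lines on $V\setminus Z$, let $E_{\sigma}$ be spanned by $E_{0}$ and the vectors of $E$ whose components lie in these lines. Each of $L/\sigma$ and $L_{1}/\sigma$ comes from the vectors whose restrictions lie in $E_{\sigma}$. Conversely $L_{1}/\sigma$ determines $E_{\sigma}$, so it determines $L/\sigma$.

Given $\sigma$, the proof of Theorem \ref{main} lets us measure $(V\setminus Z)-v$ so that $L_{1}$ becomes the direct sum of $L_{1}/\sigma$ and a system on $\{v\}$. Adjoining any line $a$ at $v$ gives a choice $\sigma^{\prime}$ with $L_{1}/\sigma^{\prime}=L_{1}/\sigma$. So $L/\sigma=L/\sigma^{\prime}$ is a minor of $L/a$. Every minor of $L$ on $T$ is a minor of some $L/\sigma$.
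\end{proof}

For fixed $h$, submodular function minimization allows us to test all sets of size $8k_{0}$ for being well-linked, and then to find $v$, in polynomial time. Apply Proposition \ref{irrel} with $T=V(H)$, and delete vertices until no well-linked set of this size remains. The rank-width is now bounded.

The graph $H$ is a vertex-minor if and only if there are coordinates on $T$, lines at the other vertices, and vectors of $L$ with components in those lines that restrict to a basis of the system presented by $H$. Lines and vectors can be encoded by partitions of $V$ into boundedly many sets, and the equation $z=Ax$ can be checked by counting modulo the characteristic. So, as in \cite{CO}, the condition is expressible in counting monadic second-order logic. Such conditions can be decided in polynomial time for $\F$-graphs of bounded rank-width \cite{CMR, KR, OS}.

By Corollary \ref{wqo}, a vertex-minor-closed class is defined by finitely many excluded vertex-minors. Each can be tested on all vertex sets of the right size.

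\subsection{Corollary \ref{states}}

Changes of coordinates in $K_{v}$ are implemented by single-site Clifford operations. Measuring $v$ along a line is implemented by a Pauli measurement, followed by corrections that depend on the outcome \cite{BB}. So a graph state can be converted to the state of any vertex-minor, and Theorem \ref{grid} shows that unbounded rank-width implies universality. The converse is the argument of \cite{VMDB}: the Schmidt rank across $Z$ is $q^{\rho(Z)}$, and single-site operations cannot increase it.

For part 2, regard $G$ and $H$ as graphs over $GF(4)$. This does not change their cut-rank functions. The two elements of $GF(4)\setminus GF(2)$ form a basis in which $\operatorname{Tr}(xy)=x_{1}y_{1}+x_{2}y_{2}$. So the $GF(4)$-graph state of a simple graph consists of two copies of its qubit graph state. Theorem \ref{grid} converts two copies of the state of $G$ to two copies of the state of $H$.

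\begin{thebibliography}{99}

\bibitem{AFFMP}R. Ascoli, B. Frederickson, S. Frederickson, C. McFarland and L. Post, Almost all graphs are vertex-minor universal, arXiv:2602.09049.

\bibitem{BB}M. Bahramgiri and S. Beigi, Graph states under the action of local Clifford group in non-binary case, arXiv:quant-ph/0610267.

\bibitem{BGMMW}H. Barabash, J. Geelen, R. McCarty, C. McFarland and P. Wollan, Finding full immersions is fixed-parameter tractable in labeled tour graphs, arXiv:2611.06776.

\bibitem{Bu1}A. Bouchet, Isotropic systems, \emph{European J. Combin.} \textbf{8} (1987), 231-244.

\bibitem{Bu2}A. Bouchet, Graphic presentations of isotropic systems, \emph{J. Combin. Theory Ser. B} \textbf{45} (1988), 58-76.

\bibitem{BHT}R. Brijder, H. J. Hoogeboom and L. Traldi, The adjacency matroid of a graph, \emph{Electron. J. Combin.} \textbf{20}(3) (2013), P27.

\bibitem{C}M. Cautr\`{e}s, N. Claudet, M. Mhalla, S. Perdrix, V. Savin and S. Thomass\'{e}, Vertex-minor universal graphs for generating entangled quantum subsystems, \emph{Proc. ICALP} 2024.

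\bibitem{CMR}B. Courcelle, J. A. Makowsky and U. Rotics, Linear time solvable optimization problems on graphs of bounded clique-width, \emph{Theory Comput. Syst.} \textbf{33} (2000), 125-150.

\bibitem{CO}B. Courcelle and S. Oum, Vertex-minors, monadic second-order logic, and a conjecture by Seese, \emph{J. Combin. Theory Ser. B} \textbf{97} (2007), 91-126.

\bibitem{DOOV}G. Ding, B. Oporowski, J. Oxley and D. Vertigan, Unavoidable minors of large 3-connected binary matroids, \emph{J. Combin. Theory Ser. B} \textbf{66} (1996), 334-360.

\bibitem{GGRW}J. Geelen, B. Gerards, N. Robertson and G. Whittle, On the excluded minors for the matroids of branch-width $k$, \emph{J. Combin. Theory Ser. B} \textbf{88} (2003), 261-265.

\bibitem{GKMW}J. Geelen, O. Kwon, R. McCarty and P. Wollan, The grid theorem for vertex-minors, \emph{J. Combin. Theory Ser. B} \textbf{158} (2023), 93-116.

\bibitem{HMPC}F. Hahn, R. McCarty, H. Poulsen Nautrup and N. Claudet, The structure of circle graph states, arXiv:2603.08847.

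\bibitem{J1}F. Jaeger, Symmetric representations of binary matroids, \emph{Ann. Discrete Math.} \textbf{17} (1983), 371-376.

\bibitem{J2}F. Jaeger, Graphes de cordes et espaces graphiques, \emph{European J. Combin.} \textbf{4} (1983), 319-327.

\bibitem{KS}T. Kailath and A. H. Sayed, Displacement structure: theory and applications, \emph{SIAM Rev.} \textbf{37} (1995), 297-386.

\bibitem{KR}M. M. Kant\'{e} and M. Rao, The rank-width of edge-coloured graphs, \emph{Theory Comput. Syst.} \textbf{52} (2013), 599-644.

\bibitem{M}R. McCarty, \emph{Local Structure for Vertex-Minors}, Ph.D. thesis, University of Waterloo, 2021.

\bibitem{ML1}J. McLaughlin, Some groups generated by transvections, \emph{Arch. Math.} \textbf{18} (1967), 364-368.

\bibitem{ML2}J. McLaughlin, Some subgroups of $SL_{n}(\mathbf{F}_{2})$, \emph{Illinois J. Math.} \textbf{13} (1969), 108-115.

\bibitem{O1}S. Oum, Rank-width and vertex-minors, \emph{J. Combin. Theory Ser. B} \textbf{95} (2005), 79-100.

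\bibitem{O2}S. Oum, Rank-width and well-quasi-ordering of skew-symmetric or symmetric matrices, \emph{Linear Algebra Appl.} \textbf{436} (2012), 2008-2036.

\bibitem{OS}S. Oum and P. Seymour, Approximating clique-width and branch-width, \emph{J. Combin. Theory Ser. B} \textbf{96} (2006), 514-528.

\bibitem{P}J. H. Przytycki, From 3-moves to Lagrangian tangles and cubic skein modules, in \emph{Advances in Topological Quantum Field Theory}, Kluwer, 2004.

\bibitem{VMDB}M. Van den Nest, A. Miyake, W. D\"{u}r and H. J. Briegel, Universal resources for measurement-based quantum computation, \emph{Phys. Rev. Lett.} \textbf{97} (2006), 150504.

\end{thebibliography}

\end{document}
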